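\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Immortal solutions of Ricci flow]{Immortal solutions of Ricci flow on connected sums of complex projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard four-manifold $m\CP^2\# n\bCP$ carries a smooth Ricci flow defined for all positive time whenever its signature and Euler number satisfy $5|\sigma|\leq 3\chi-C_0$, for a universal constant $C_0$. Asymptotically this is nine tenths of the range allowed by the Hitchin-Thorpe inequality. In particular, every closed simply connected smooth four-manifold carries such a flow after connected sum with any sufficiently large number of copies of $\CP^2$ blown up at one point.
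\end{abstract}

\maketitle

\section{\bf Introduction}

This paper concerns the Ricci flow
\begin{equation}\label{rf}
\frac{\partial g}{\partial t}=-2\Ric(g)
\end{equation}
on the four-manifolds
$$M_{m,n}=m\CP^2\,\#\,n\bCP$$
with their standard smooth structures. They admit metrics of positive scalar curvature, and their second homology is spanned by disjoint spheres of self-intersection $\pm1$. We write $X=M_{1,1}$ for $\CP^2$ blown up at one point.

Song \cite{So} showed that a $U(2)$-invariant K\"ahler solution on $X$ ends in a Type I singularity, modeled on a shrinking soliton along the exceptional sphere when the volume stays positive. He took this as evidence that the flow carries out a canonical surgery with mild singularities. For K\"ahler surfaces the Type I bound is now known in full, by Conlon-Hallgren-Ma \cite{CHM}, Cifarelli-Conlon-Hallgren-Zhang \cite{CCHZ} and Xu-Zhang \cite{XZ}. The Type I bound for the scalar curvature of K\"ahler solutions in all dimensions is due to Jian-Song \cite{JS}.

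For a K\"ahler solution the surgery is unavoidable, because the area of an exceptional curve decreases linearly. In real dimension three, the flow finds the connected sum decomposition from any initial metric, and every solution on a closed simply connected manifold becomes singular \cite{P2}. One would like to know whether the topology of a four-manifold forces surgery in the same way when the metric is not K\"ahler.

In real dimension eight, Catanese-LeBrun \cite{CL} found a manifold with Einstein metrics of both signs, and hence with both finite time and immortal solutions. In dimension four, Deruelle-Ozuch \cite{DO} constructed immortal solutions on resolutions of Einstein orbifolds whose curvature operator is negative definite on self-dual forms, such as hyperbolic orbifolds. They also constructed ancient solutions on manifolds homeomorphic to connected sums of $S^2\times S^2$.

Our main result is that on most of the manifolds $M_{m,n}$ the flow can avoid surgery altogether. We write $\chi=m+n+2$ and $\sigma=m-n$.

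\begin{theorem}\label{main}
There is a constant $C_0$ such that if
$$5|\sigma|\leq 3\chi-C_0,$$
then (\ref{rf}) has a smooth solution $g(t)$ on $M_{m,n}\times[0,\infty)$. It has the following properties, for some $C>0$.
\begin{enumerate}
\item[(1)] $|\Ric|\leq C(1+t)^{-1}$, $\operatorname{diam}\leq C(1+t)^{1/2}$ and $\Vol\geq C^{-1}(1+t)^2$.
\item[(2)] As $t\to\infty$, the $L^2$ norm of the traceless Ricci tensor tends to zero, and $t^{-1}g(t)$ converges in the Gromov-Hausdorff sense to a compact Einstein orbifold of negative scalar curvature.
\item[(3)] $t\sup|\Rm|\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

By the Gauss-Bonnet and signature formulas, a solution with property (2) can exist only if the Hitchin-Thorpe inequality $|\sigma|\leq\frac23\chi$ holds. Theorem \ref{main} reaches the slope $\frac35$.

If $N$ is any closed simply connected smooth four-manifold, then by Wall's theorem \cite{W}, $N\# kX$ is diffeomorphic to some $M_{m,n}$ for all large $k$. Its signature does not depend on $k$, so we obtain the following.

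\begin{corollary}
For every closed simply connected smooth four-manifold $N$ there is $k_0$ such that $N\# kX$ carries an immortal Ricci flow for all $k\geq k_0$.
\end{corollary}

The initial metrics are obtained by gluing Eguchi-Hanson spaces of both orientations into a nodal K\"ahler-Einstein surface of general type. Mixing the orientations is an idea of Page, which Brendle-Kapouleas \cite{BK} used with a finite symmetry group to build an ancient solution near a flat orbifold. The law governing the size of a bubble was found by Deruelle-Ozuch \cite{DO}, starting from the obstruction of Biquard \cite{Bi}. The existence theorem of \cite{DO} does not apply to our orbifolds, since the self-dual curvature of a K\"ahler surface has a kernel and our orbifolds have moduli. In place of a fixed point construction, we prove an a priori bound for the curvature of $\Lambda^+$ and recover the law from its integral over a minimal sphere. The diffeomorphism type is identified by the methods of Mandelbaum \cite{Ma} and Gompf \cite{Go} for decomposing fiber sums.

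Section 2 sets up the gluing and states a general existence theorem. Section 3 contains the curvature estimates, and section 4 proves long time existence. In section 5 we construct the orbifolds and prove Theorem \ref{main}. Section 6 gives further examples and describes what the method does not reach.

\section{\bf Eguchi-Hanson resolutions}

We will work with the normalized flow
\begin{equation}\label{nrf}
\frac{\partial g}{\partial t}=-2E,\qquad E=E(g)=\Ric(g)+g.
\end{equation}
If $g(t)$ solves (\ref{nrf}), then $(1+2t)\,g(\frac12\log(1+2t))$ solves (\ref{rf}). Let $D_t$ be the time derivative in evolving orthonormal frames. On symmetric $2$-tensors put $L=\nabla^*\nabla-2\mathring R$, where $(\mathring Rh)_{ij}=R_{ikjl}h_{kl}$ and $\mathring Rg=\Ric$. Then
\begin{equation}\label{evE}
D_tE=-LE.
\end{equation}

We normalize the curvature operator so that $\langle\Rm(e_1\wedge e_2),e_1\wedge e_2\rangle$ is the sectional curvature. Given an orientation, we write its restriction to $\Lambda^+$ as
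$$F=A+B,\qquad A:\Lambda^+\to\Lambda^+,\quad B:\Lambda^+\to\Lambda^-.$$
Then $\tr A=R/4$, the block $B$ is equivalent to the traceless Ricci tensor, and $F$ is a constant multiple of the curvature of the bundle $\Lambda^+$. By \cite{H},
\begin{equation}\label{evF}
(D_t-\Delta)A=F*F+2A,\qquad (D_t-\Delta)B=\Rm*B+2B.
\end{equation}

Let $(Y,g_Y)$ be a compact connected $4$-orbifold with $\Ric=-g_Y$. We assume that its singular set $P$ is finite and nonempty, and that each $p\in P$ is modeled on $\RR^4/\pm1$. Let $G\cong\ZZ_2\times\ZZ_2$ act isometrically on $Y$, subject to the following conditions.

\begin{itemize}
\item[(H1)] $G$ fixes each $p\in P$, and in suitable normal coordinates at $p$ it acts as the group of diagonal matrices in $SO(4)$, modulo $\pm1$.
\item[(H2)] $L_{g_Y}\geq0$ on $G$-invariant tensors. There is a smooth finite dimensional family of $G$-invariant orbifold metrics through $g_Y$, all with $E=0$, to which every $G$-invariant element of $\ker L_{g_Y}$ is tangent modulo Lie derivatives of $g_Y$.
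\end{itemize}

Choose an orientation near each $p\in P$, independently of the other points. Replacing a small ball at $p$ by the disc bundle over $S^2$ with Euler number $-2$ in this orientation gives a closed manifold $M$, which we call a \emph{resolution} of $Y$. Let $U_p\subset M$ be the part coming from a fixed small ball about $p$. On $U_p$, the tensors $A,B,F$ always refer to the orientation chosen at $p$.

\begin{theorem}\label{gen}
If (H1) and (H2) hold, then every resolution $M$ of $Y$ carries an immortal solution of (\ref{rf}) with properties (1)--(3) of Theorem \ref{main}.
\end{theorem}

The proof occupies sections 2--4. By (H1), the three coordinate lines in $\Lambda^+_p$ carry distinct characters of $G$, so they are eigenlines of $A_{g_Y}(p)$. Since the trace is $-1$, one of them is spanned by a unit form $\omega_p$ with eigenvalue
\begin{equation}\label{mu}
\mu_p\leq-\tfrac13.
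\end{equation}
Take the Eguchi-Hanson metric of scale $\eta$ which is K\"ahler for the complex structure determined by $\omega_p$. It is $G$-invariant and differs from the flat metric by $O(\eta^4|x|^{-4})$. We join it to $g_Y$ with a radial cutoff on $\{\eta^{1/2}\leq|x|\leq2\eta^{1/2}\}$ and call the result $g^\eta$. On this annulus both metrics differ from the flat one by $O(|x|^2)$, and inside it $F=0$. Hence on $U_p$
\begin{equation}\label{init}
|\nabla^j\Rm|\leq C_j(\eta+|x|)^{-2-j},\qquad |\nabla^jF|\leq C_j(\eta^{1/2}+|x|)^{-j}.
\end{equation}
Also $\|E(g^\eta)\|_{L^2}\leq C\eta$. Fix $K_0\geq1$ bounding $|F|$ for $g_Y$ and for all $g^\eta$.

Let $g(t)$ solve (\ref{nrf}) with $g(0)=g^\eta$. It is $G$-invariant. Let $Y_\delta\subset M$ be the complement of the $\delta$-neighborhood of $P$ in $Y$, and take $\eta\leq\delta^4$. We assume that for $t\in[0,T]$,
\begin{equation}\label{ass}
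\sup_{U_p}|F|\leq K\ \ (p\in P),\qquad \|g(t)-g_Y\|_{C^5(Y_\delta)}\leq\delta,\qquad \Vol_{g(t)}(M\setminus Y_\delta)\leq\delta.
\end{equation}
Our aim is to improve each bound by a factor of two. The constant $K$ will be a large absolute multiple of $K_0$. Constants $C,c$ may depend on $K$ but not on $\delta,\eta,T$, and $\delta$ is always small in terms of $K$. By \emph{a sequence} we mean a sequence of such solutions with $\delta_i\to0$, together with times $t_i\in[0,T_i]$. We pass to subsequences freely and omit the index $i$.

\begin{lemma}\label{str}
Each $U_p$ contains a $G$-invariant minimal sphere $S_p(t)$, depending smoothly on $t$ and equal to the zero section at $t=0$. Put
$$\ep_p=\operatorname{Area}(S_p)^{1/2},\qquad r=\ep_p+d_{g(t)}(\cdot,S_p)\ \text{ on }U_p,$$
and put $r=1$ outside the sets $U_p$. Then the following hold.
\begin{enumerate}
\item[(1)] Along a sequence, $(M,g)$ converges to $Y$ in the Gromov-Hausdorff sense and $\ep_p\to0$. The metrics $\ep_p^{-2}g$, based on $S_p$, converge smoothly to an Eguchi-Hanson space with $\Lambda^+$ flat, and $S_p$ converges to its zero section. If $\ep_p\ll s\ll1$, then $s^{-2}g$ converges to $\RR^4/\pm1$, smoothly away from the vertex.
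\item[(2)] $|\nabla^j\Rm|\leq C_jr^{-2-j}$ on $M$, and $|\nabla^jF|\leq C_jr^{-j}$ on $U_p$.
\item[(3)] $|\ep_p'|\leq C\ep_p$, and the normal velocity of $S_p$ is at most $C\ep_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{ass}), $|\Ric|\leq C$. Volume comparison and the last bound in (\ref{ass}) show that every point is within $o(1)$ of $Y_\delta$. So $(M,g)\to Y$, with convergence of volume. In particular the diameter and the Sobolev constant are bounded. By the Gauss-Bonnet formula, so is $\|\Rm\|_{L^2}$.

Let $\varrho$ be the $C^{1,1/2}$ harmonic radius at $(x,t)$, truncated at a small constant. We first prove (2) with $\varrho$ in place of $r$. Let $s$ be a small fixed multiple of $\varrho$. During a time $s^2$ the metric changes by a factor $1+O(s^2)$, so it stays $C^0$-close to the Euclidean metric in the harmonic chart. If $t\geq s^2$, we apply pseudolocality \cite[Theorem 10.1]{P1} from time $t-s^2$. If $t<s^2$, the chart is almost Euclidean for $g^\eta$, which forces $\varrho\leq C(\eta+|x|)$. In this case we use (\ref{init}) and the form of pseudolocality with an initial curvature bound \cite{Lu}. Shi's estimates, with initial derivative bounds in the second case, control $\nabla^j\Rm$ on a backward parabolic neighborhood of size $c\varrho$, cut off at $t=0$. There (\ref{evF}) is a linear parabolic system for $F$ with controlled coefficients, and the bounds on $\nabla^jF$ follow.

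Since $Y$ has volume density $1/2$ at $p$, the maximum of $|\Rm|$ on $U_p$ tends to infinity along a sequence. Rescale at a maximum point $q$. We obtain a smooth complete non-flat limit with $F=0$, finite $\|\Rm\|_{L^2}$, and asymptotic volume ratio at least $1/2$. By \cite{BKN} it is ALE, and its group at infinity must be $\{\pm1\}$. It is simply connected, since otherwise its universal cover would have volume ratio $1$ and be flat. Hence it is hyperk\"ahler, and by \cite{Kr} it is an Eguchi-Hanson space.

The volume ratio of balls about $q$ is thus close to $1/2$ both at large multiples of the curvature scale and at small fixed radii. By volume comparison it tends to $1/2$ at all intermediate scales. A limit at such a scale is a metric cone \cite{CC}, and the convergence is $C^{1,\alpha}$ off a finite set \cite{An}. The limit is therefore $\RR^4/\pm1$.

The zero section of the Eguchi-Hanson space is a holomorphic curve whose normal bundle $\OO(-2)$ has no holomorphic sections. So it has no Jacobi fields. The implicit function theorem gives a unique nearby minimal sphere $S_p$, which by uniqueness is $G$-invariant and smooth in $t$. The two preceding paragraphs now give $\varrho\geq cr$, and (1) and (2) follow. For (3), use $|E|\leq C$ in the first variation of area, and $|\nabla^jE|\leq C_j\ep_p^{-j}$ in the time derivative of the minimal surface equation.
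\end{proof}

\section{\bf A bound for the curvature of $\Lambda^+$}

In this section we improve the first bound in (\ref{ass}) and show that the spheres $S_p$ shrink. We work in a single $U_p$ and write $S=S_p$, $\ep=\ep_p$.

\begin{lemma}\label{neck}
Let $w=\ep^{1/2}r^{-5/2}+r^{-3/2}$. Then $|\nabla^j\Rm|\leq C_jr^{-j}w$ on $U_p$.
\end{lemma}

\begin{proof}
Regard $\Rm$ as a $\Lambda^2$-valued $2$-form. By the Bianchi identities it is closed, and its divergence is a linear expression in $\nabla\Ric$. This is an elliptic system whose right side is controlled by Lemma \ref{str}(2). It is therefore enough to treat $j=0$.

Suppose that the maximum of $|\Rm|/w$ tends to infinity along a sequence, and is attained at $x$. By Lemma \ref{str}(2), $\ep\ll r(x)\ll1$. Rescale the metric by $r(x)^{-2}$ and normalize the curvature tensor to have norm one at $x$. By elliptic estimates it converges to a nonzero $\Lambda^2$-valued $2$-form $W$ on $(\RR^4\setminus\{0\})/\pm1$ with
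$$|W(y)|\leq|y|^{-5/2}+|y|^{-3/2}.$$
The form $W$ is closed. It is also coclosed, because $r|\nabla\Ric|\leq C$ and $|\Rm|(x)\to\infty$. So its components are harmonic, and expansion in spherical harmonics gives $W=|y|^{-2}W_0$ with $W_0$ constant. Being coclosed now means that $\iota_yW_0=0$ for all $y$. Thus $W=0$, a contradiction.
\end{proof}

\begin{lemma}\label{AB}
On $U_p$ we have
$$|\nabla A|\leq C\min(t,1)^{-1/2},\qquad |A|\leq2K_0,\qquad |B|\leq2K_0+C(\ep/r)^{1/2}.$$
Moreover $\ep\sup_{U_p}|\nabla A|\to0$ along every sequence.
\end{lemma}

\begin{proof}
Let $\nu_{t'}$ be the heat kernel measure based at $(x,t)$, for $0<t-t'\leq\min(t,1)$. Over such an interval the metrics are uniformly equivalent, and so are the functions $r$. The Sobolev inequality and the bound on $\partial_tg$ give, by the usual Nash-Davies argument,
$$d\nu_{t'}\leq C(t-t')^{-2}\exp\Big(-\frac{d(x,\cdot)^2}{C(t-t')}\Big)dV.$$
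Balls of radius $s$ have volume at most $Cs^4$. Hence for $0\leq a<4$,
\begin{equation}\label{hk}
\int r^{-a}d\nu_{t'}\leq C(t-t')^{-a/2},\qquad \int\!\!\int_{U_p} r^{-5/2}d\nu_{t'}\,dt'\leq Cr(x)^{-1/2}.
\end{equation}
Let $\phi$ be a fixed cutoff function supported in $U_p$ and equal to $1$ on the resolution of a smaller ball. Where $\phi\neq1$, the lemma follows from (\ref{ass}). If $Q$ is one of $A,B,\nabla A$, then Duhamel's formula gives, for $0<s\leq\min(t,1)$,
\begin{equation}\label{duh}
|\phi Q|(x,t)\leq\int|\phi Q|\,d\nu_{t-s}+\int_{t-s}^t\!\int\phi\,|(D_t-\Delta)Q|\,d\nu_{t'}\,dt'+Cs.
\end{equation}

We start with $Q=\nabla A$. Commuting $\nabla$ with $D_t-\Delta$ on sections of $\operatorname{End}\Lambda^+$ produces only the Ricci tensor, the curvature of $\Lambda^+$, and their first derivatives. So (\ref{evF}) gives
$$|(D_t-\Delta)\nabla A|\leq C|\nabla F|\leq C/r.$$
Taking $s=\min(t,1)$ in (\ref{duh}) and using (\ref{hk}) proves the first estimate. For $t\leq1$ we can instead bound the first term of (\ref{duh}) by (\ref{init}), which gives $|\nabla A|\leq C\eta^{-1/2}\leq C\ep^{-1/2}$. This proves the last assertion.

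For $Q=A$ and $t\leq1$, (\ref{duh}) gives $|A|\leq K_0+Ct$. This suffices up to a fixed time $t_0>0$. After $t_0$ the function $|A|$ is uniformly Lipschitz, so $|A|\leq K_0+o(1)$ by the convergence to $g_Y$ away from $p$.

For $Q=B$, Lemma \ref{neck} and (\ref{hk}) bound the last two terms of (\ref{duh}) by $Cs^{1/4}+C(\ep/r)^{1/2}$. Fix $s_0\leq1$ with $Cs_0^{1/4}\leq1$, and take $s=\min(t,s_0)$. If $s=t$, the first term is at most $K_0$. If $s=s_0$, it tends to zero along a sequence, since $B$ is bounded and tends to zero away from $p$.
\end{proof}

The constant in front of $(\ep/r)^{1/2}$ depends on $K$. The next lemma lets us remove this dependence.

\begin{lemma}\label{forms}
There is an absolute constant $C_1$ such that every bounded closed anti-self-dual form $\beta$ on the Eguchi-Hanson space, with zero section $S$ of area one, satisfies
$$\sup|\beta|\leq C_1\Big(\limsup_{r\to\infty}|\beta|+\Big|\int_S\beta\Big|\Big).$$
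\end{lemma}

\begin{proof}
Constants in this proof are absolute. We have $\Delta|\beta|\geq-C|\Rm||\beta|$ and $|\Rm|=O(r^{-6})$. The maximum principle gives
$$|\beta|\leq\limsup_{r\to\infty}|\beta|+Cr^{-2}\sup|\beta|.$$
If the lemma failed, a limit of counterexamples with $\sup|\beta|=1$ would be a nonzero closed anti-self-dual form $\beta=O(r^{-2})$ with $\int_S\beta=0$. Such a form is exact, say $\beta=d\alpha$. We argue as for the decay of instantons in gauge theory. For large $s$,
$$I(s):=\int_{\{r\leq s\}}|\beta|^2=-\int_{\{r=s\}}\alpha\wedge\beta\leq Cs\int_{\{r=s\}}|\beta|^2=CsI'(s).$$
Indeed, the boundary integral does not depend on the choice of primitive on $\{r=s\}\cong\mathbb{RP}^3$, and some primitive there has $\|\alpha\|_{L^2}\leq Cs\|\beta\|_{L^2}$. Thus $I$ grows at least like a positive power of $s$. This contradicts $I(s)=O(\log s)$.
\end{proof}

\begin{proposition}\label{key}
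If $K$ is a large absolute multiple of $K_0$ and $\delta$ is small, then $|F|\leq K/2$ on $U_p\times[0,T]$, and $\ep'\leq-\ep/4$ for $t\in[1,T]$.
\end{proposition}

\begin{proof}
Take a sequence and pass to the Eguchi-Hanson limit. By Lemma \ref{str}(2), the components of $A$ and $B$ in orthonormal frames, taken without rescaling, converge smoothly. We keep the same notation for the limits. By Lemma \ref{AB}, $A$ is parallel, $|A|\leq2K_0$, and $\limsup_{r\to\infty}|B|\leq2K_0$.

Let $\omega$ be a parallel self-dual form on the limit. The Bianchi identity shows that $A\omega+B\omega$ is closed. Since $A\omega$ is parallel, $B\omega$ is closed. We claim that
\begin{equation}\label{flux}
\int_S(A\omega+B\omega)=0.
\end{equation}
Before passing to the limit, sweep out $S$ by based loops $c_\theta$, $0\leq\theta\leq1$, with $c_0$ and $c_1$ constant. Let $H(\theta)\in SO(3)$ be the holonomy of $\Lambda^+$ around $c_\theta$. Up to sign, $\int_0^1H^{-1}H'd\theta$ is the integral over $S$ of the curvature of $\Lambda^+$, transported to the base point. Now $H'=O(\ep^2)$ and $H(0)=H(1)=\mathrm{Id}$. Hence
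$$\int_0^1H^{-1}H'd\theta=\int_0^1(H^{-1}-\mathrm{Id})H'd\theta=O(\ep^4).$$
Dividing by $\ep^2$ and taking the limit proves (\ref{flux}).

Lemma \ref{forms} now bounds $|B|$ on the limit by an absolute multiple of $K_0$. At points with $r/\ep\to\infty$, Lemma \ref{AB} gives $|B|\leq2K_0+o(1)$ directly. This proves the first assertion.

Suppose next that $t\geq1$ along the sequence. Write the unit tangent bivector of $S$ as $e_1\wedge e_2=(\omega^++\omega^-)/\sqrt2$, with $\omega^\pm\in\Lambda^\pm$. Then
$$R_{11}+R_{22}=\frac R2+R_{1212}-R_{3434}=\frac R2+2\langle B\omega^+,\omega^-\rangle.$$
Since $S$ is minimal,
$$\frac{d}{dt}\ep^2=-\int_S\Big(\frac R2+2+2\langle B\omega^+,\omega^-\rangle\Big).$$
The Lipschitz bound for $A$ gives $R\to-4$ on $S$. In the limit $S$ is holomorphic, so $\omega^+$ is the restriction of a parallel form. By (\ref{flux}),
\begin{equation}\label{rate}
\ep'/\ep\to\langle A\omega^+,\omega^+\rangle,
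\end{equation}
where the right side is constant on $S$.

It remains to identify this constant. Let $\gamma$ be the nontrivial element of $G$ fixing $\omega_p$. In the complex coordinates determined by $\omega_p$ it is $(z_1,z_2)\mapsto(-z_1,z_2)$. So it acts trivially on $H_2(U_p)$, and its fixed set in $U_p$ consists of two fibers of the disc bundle. Along these two discs $\gamma$ acts on $\Lambda^+$ as a rotation through $\pi$. The axis is an eigenline of $A$, with a continuous eigenvalue $\mu$.

Consider the resolution of a small ball about $p$, far along the sequence. By the Lipschitz bound, the spectrum of $A$ there is everywhere close to that of $A_{g_Y}(p)$. Where the two discs meet its boundary, $\mu$ is close to $\mu_p$. By connectedness $\mu$ is close to $\mu_p$ on the parts of the discs inside.

The sphere $S$ generates $H_2(U_p)$, so $\gamma$ preserves its orientation and fixes a point of it. At that point $\omega^+$ is fixed by $\gamma$ and spans the axis. The limit in (\ref{rate}) is therefore $\mu_p$, and (\ref{mu}) completes the proof.
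\end{proof}

\section{\bf Long time existence}

We now show that $E$ decays exponentially in $L^2$, and use this to improve the remaining bounds in (\ref{ass}). In this section $\ep=\max_p\ep_p$ and $q=5/2$, so that $W^{2,q}\subset C^0$. All tensors are $G$-invariant. The first lemma expresses the integrability in (H2), in the spirit of \v Se\v sum \cite{Se}.

\begin{lemma}\label{integ}
Suppose that smooth orbifold metrics $\hat g_i$ converge to $g_Y$ in $W^{2,q}$. Then for every $k\in\ker L_{g_Y}$,
$$\int_Y\langle E(\hat g_i),k\rangle=o\big(\|E(\hat g_i)\|_{L^q}\big).$$
\end{lemma}

\begin{proof}
The linearization of the harmonic map equation at the identity of $Y$ is $\Delta-1$, which is invertible. So there are equivariant harmonic maps $(Y,\hat g_i)\to(Y,g_Y)$ converging to the identity in $W^{3,q}\subset C^1$. Pushing $\hat g_i$ forward changes the integral by $o(\|E(\hat g_i)\|_{L^q})$. We may thus assume that the DeTurck vector field of $\hat g_i$ relative to $g_Y$ vanishes.

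Let $\Phi(g)$ be the sum of $E(g)$ and the DeTurck term. It is a smooth map $W^{2,q}\to L^q$ near $g_Y$, with derivative $\frac12L_{g_Y}$. Putting the family in (H2) into the same gauge, we see that $\Phi$ vanishes on a submanifold with tangent space $\ker L_{g_Y}$ at $g_Y$. Write $\hat g_i=\bar g_i+h_i$, with $\bar g_i$ on this submanifold and $h_i\perp\ker L_{g_Y}$. Then
$$E(\hat g_i)=\Phi(\hat g_i)=\tfrac12L_{g_Y}h_i+o(\|h_i\|_{W^{2,q}}).$$
Hence $\|h_i\|_{W^{2,q}}\leq C\|E(\hat g_i)\|_{L^q}$, and pairing with $k$ gives the result.
\end{proof}

\begin{proposition}\label{decay}
If $\delta$ is small, then on $[0,T]$,
$$\frac{d}{dt}\|E\|_{L^2}^2\leq-c\|E\|_{L^2}^2+C\ep^{1/20}.$$
\end{proposition}

\begin{proof}
By (\ref{evE}), the derivative is $-2\mathcal Q(E)$, where
$$\mathcal Q(h)=\int_M\Big(|\nabla h|^2-2\langle\mathring Rh,h\rangle+\tfrac12(\tr E)|h|^2\Big).$$
Let $\lambda=\|E\|_{W^{1,2}}$. The Sobolev inequality and the bound on $\|\Rm\|_{L^2}$ give $\mathcal Q(E)\geq-C\lambda^2$. This settles the case $\lambda\leq\ep^{1/40}$. It remains to show that along a sequence with $\lambda\geq\ep^{1/40}$, the tensors $h=E/\lambda$ satisfy $\liminf\mathcal Q(h)\geq c_0$, for some $c_0>0$ depending only on $Y$.

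Away from $P$, the tensors $h$ converge weakly in $W^{1,2}$ to a tensor $h_\infty$. It lies in $W^{1,2}(Y)$, because points have zero capacity. Since $h$ is bounded in $L^4$, we have $\|h\|_{L^2}\to\|h_\infty\|_{L^2}$, and the term containing $\tr E$ tends to zero.

The curvature term does not concentrate at $P$. Indeed, fix a large number $\ell$. In $U_p$, the bound $|E|\leq C$ gives
$$\int_{\{r\leq\ell\ep_p\}}|\Rm||h|^2\leq C(\ell)\,\ep_p^2\lambda^{-2}\to0,$$
and Lemma \ref{neck} gives
$$\int_{\{\ell\ep_p\leq r\leq1/\ell\}}|\Rm||h|^2\leq C\Big(\int_{\{\ell\ep_p\leq r\leq1/\ell\}}w^2\Big)^{1/2}\leq C\ell^{-1/2}.$$
Thus $\int_M\langle\mathring Rh,h\rangle\to\int_Y\langle\mathring Rh_\infty,h_\infty\rangle$.

We claim that $h_\infty\perp\ker L_{g_Y}$. Let $s\to0$ so slowly that $s\gg\ep^{1/2}$ and $\|g-g_Y\|_{C^5(Y_{s/4})}\leq s$. On $\{\ep_p^{1/2}\leq r\leq s\}$, Lemma \ref{neck} gives $|\nabla^j\Rm|\leq C_jr^{-3/2-j}$. Together with Lemma \ref{str}(1), this shows that each dyadic annulus has a chart into $\RR^4/\pm1$ in which the metric is flat up to a scale invariant error $O(r^{1/2})$. By averaging, the charts can be taken equivariant. Consecutive charts agree up to the same error after an isometry of the cone. We patch them as in \cite{BKN}, working inward from the normal coordinates of $g_Y$ at radius $s$. This gives coordinates on the whole region with $|x|$ comparable to $r$ and
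$$|\partial^j(g-g_{\RR^4})|\leq C|x|^{1/2-j},\qquad j\leq2.$$
Cut off $g-g_{\RR^4}$ where $|x|$ is comparable to $\ep_p^{1/2}$, and extend by the flat cone. We obtain an orbifold metric $\hat g$ on $Y$ which equals $g$ on $Y_s$. Since
$$\big\||x|^{-3/2}\big\|_{L^q(|x|\leq\rho)}=C\rho^{1/10},$$
we have $\hat g\to g_Y$ in $W^{2,q}$ and
$$\|E(\hat g)\|_{L^q}\leq C\|E\|_{L^q}+C\ep^{1/20}\leq C\lambda.$$
So $E(\hat g)/\lambda$ converges to $h_\infty$ weakly in $L^q$, and Lemma \ref{integ} proves the claim.

By (H2) there is $c_0\in(0,1)$ such that $\int\langle L_{g_Y}k,k\rangle\geq c_0\|k\|^2_{W^{1,2}}$ for all $k\perp\ker L_{g_Y}$. We apply this to $h_\infty$ and use lower semicontinuity:
$$\mathcal Q(h)\geq\|\nabla h\|_{L^2}^2-(1-c_0)\|\nabla h_\infty\|_{L^2}^2+c_0\|h_\infty\|_{L^2}^2-o(1)\geq c_0-o(1).$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Fix $K$ and then $\delta$ so that the preceding results hold. For small $\eta$, (\ref{ass}) holds strictly at $t=0$. Suppose that it holds on $[0,T]$. Lemma \ref{str}(3) and Propositions \ref{key} and \ref{decay} give
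\begin{equation}\label{rates}
c\eta e^{-Ct}\leq\ep_p(t)\leq C\eta e^{-t/4},\qquad \|E\|_{L^2}\leq C\eta^{1/40}e^{-ct}.
\end{equation}

Since $|E|\leq C$ and $|\nabla E|\leq C/r$, we have $|E|\geq\frac12|E|(x)$ on the ball of radius $c\,r(x)|E|(x)$ about any point $x$. Hence
$$|E|\leq C\|E\|_{L^2}^{1/3}r^{-2/3}.$$
The part of a minimizing geodesic lying in $\{r\leq s\}$ has length at most $Cs$. So the integral of $r^{-2/3}$ along it is bounded, and for all $x,y\in M$ and almost every $t$,
\begin{equation}\label{dist}
\Big|\frac{d}{dt}d_{g(t)}(x,y)\Big|\leq C\eta^{1/120}e^{-ct}.
\end{equation}
The spheres move with speed at most $C\eta e^{-t/4}$. Therefore $d_{g(t)}(x,S_p(t))$ changes by at most $C\eta^{1/120}$ over $[0,T]$. If $\eta$ is small in terms of $\delta$, then $r\geq c\delta$ on $Y_\delta\times[0,T]$.

Interpolation between (\ref{rates}) and Lemma \ref{str}(2) now gives
$$\|E\|_{C^5(Y_\delta)}\leq C(\delta)\eta^{1/80}e^{-ct}.$$
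Also $|\frac{d}{dt}\Vol(M\setminus Y_\delta)|\leq C\|E\|_{L^2}$. Integrating in time, we obtain the last two bounds in (\ref{ass}) with right side $\delta/2$, provided $\eta$ is small. The choice of $\eta$ does not depend on $T$. With Proposition \ref{key}, this shows that (\ref{ass}) holds as long as the solution exists. By (\ref{rates}) and Lemma \ref{str}(2), the curvature is bounded on bounded time intervals, so the solution is immortal.

Along (\ref{nrf}) the Ricci curvature and the diameter are bounded, and the volume is bounded below. This is property (1). The maximum of $|\Rm|$ is at least $c\ep^{-2}\to\infty$, which is property (3). By (\ref{dist}) the distance functions converge uniformly, so there is a Gromov-Hausdorff limit. Since $\|\Rm\|_{L^2}$ is bounded and $\|E\|_{L^2}\to0$, it is an Einstein orbifold with $\Ric=-g$, by \cite{An,BKN}. This gives property (2).
\end{proof}

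\section{\bf Genus two fibrations}

In this section we construct orbifolds satisfying (H1) and (H2) whose resolutions include the manifolds of Theorem \ref{main}.

Fix $s\in\{1,\dots,20\}$ and distinct real numbers $u_1,\dots,u_s$. Let $Z$ be the blow-up of $\CP^1\times\CP^1$ at the $2s$ points $(u_j,0)$ and $(u_j,\infty)$, with exceptional curves $e_j^0$ and $e_j^\infty$. We regard $Z$ as fibered over the first factor. Let $f$ be the fiber class and $h$ the class of the other ruling. The proper transform $\Gamma_j$ of the fiber over $u_j$ is a $(-2)$-curve. The classes
$$D_0=h+sf-\sum_je_j^0,\qquad D_\infty=h+sf-\sum_je_j^\infty$$
are base point free, and their general members are sections. They have degree zero on each $\Gamma_j$, and $K_Z\cdot D_0=K_Z\cdot D_\infty=-s-2$.

Let $d\in\{1,2\}$ have the parity of $s$. Take the union of three general real members of $|D_0|$, three of $|D_\infty|$, and $d$ real fibers. By Bertini's theorem, a small general real perturbation of it is a smooth connected curve
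$$D\in|3D_0+3D_\infty+df|.$$
This curve is disjoint from the $\Gamma_j$ and satisfies $K_Z\cdot D<0$. There is an interval $J\subset\RR\setminus\{u_1,\dots,u_s\}$ over which each fiber meets $D$ in six distinct real points.

Choose an even number $b\geq2$ of fibers $f_1,\dots,f_b$ over $J$. The divisor
$$\mathcal B=D+\sum_j\Gamma_j+\sum_if_i\ \sim\ 6h+af-4\sum_j(e_j^0+e_j^\infty),\qquad a=7s+d+b,$$
is divisible by two. Take the double cover of $Z$ branched along $\mathcal B$ and contract the $(-1)$-curves lying over the $\Gamma_j$. The result $Y$ is a complex surface with $6b$ nodes, fibered over $\CP^1$ with general fiber a curve $\Sigma$ of genus two. Let $G$ be generated by the covering involution $\tau$ and complex conjugation.

\begin{lemma}\label{KE}
There is $b_0$, depending only on $Z$ and $D$, such that for $b\geq b_0$ the orbifold $Y$ has a K\"ahler-Einstein metric satisfying (H1) and (H2).
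\end{lemma}

\begin{proof}
Let $Z'$ be obtained from $Z$ by contracting the $\Gamma_j$. The map $Y\to Z'$ is finite, and $K_Y$ is the pullback of $K_{Z'}+\frac12D+\frac b2f$. The class $K_{Z'}+\frac12D$ has degree $1$ on $f$ and degree $\frac12$ on each $e_j^0$ and $e_j^\infty$. It is thus ample relative to the fibration, and $K_Y$ is ample for large $b$. The orbifold Aubin-Yau theorem \cite{Kob} gives a unique K\"ahler metric with $\Ric=-g_Y$. By uniqueness it is $G$-invariant.

Near a node, $Y$ has the equation $y^2=x_1x_2$ in coordinates defined over $\RR$. It is uniformized by $x_1=z_1^2$, $x_2=z_2^2$, $y=z_1z_2$. The generators of $G$ become $(z_1,z_2)\mapsto(-z_1,z_2)$ and $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$. This proves (H1).

For (H2) we use Koiso's description of $L$ on a K\"ahler-Einstein space with $\Ric=-g$; see \cite{Ko} and \cite[Chapter 12]{Be}. On Hermitian tensors, viewed as $(1,1)$-forms, $L$ is the Hodge Laplacian plus $2$. On anti-Hermitian tensors, viewed as $(0,1)$-forms with values in $T_Y$, it is a positive multiple of the $\bar\partial$-Laplacian. Hence $L\geq0$, and $\ker L$ embeds in the orbifold cohomology group $H^1(Y,T_Y)$. Moreover, the K\"ahler-Einstein metric varies smoothly in a smooth family of complex structures. The resulting metrics realize, modulo Lie derivatives, those elements of $\ker L$ whose classes are tangent to the family. These facts rest on local identities and the implicit function theorem, so they hold on orbifolds and equivariantly.

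It is therefore enough to prove that $H^2(Y,T_Y)^\tau=0$. The $\tau$-invariant part of the Kuranishi space is then smooth with tangent space $H^1(Y,T_Y)^\tau$, and its real points give the required family.

By Serre duality, we must show that a $\tau$-invariant section of $\Omega^1_Y\otimes K_Y$ vanishes. Near a smooth point of the branch curve, write the cover as $y^2=x$, with second coordinate $v$. The invariant sections are generated by
$$dy\otimes(dy\wedge dv)=\frac{dx}{4x}\otimes(dx\wedge dv),\qquad dv\otimes(y\,dy\wedge dv)=\frac12dv\otimes(dx\wedge dv).$$
So our section descends to a section of $\Omega^1_Z(\log\mathcal B)\otimes K_Z$ on $Z\setminus\bigcup\Gamma_j$, where it extends over the nodes of $\mathcal B$ by Hartogs' theorem. Its residue along $D$ is a section of $K_Z|_D$, and vanishes because $K_Z\cdot D<0$. On a general fiber it is then a holomorphic section of $(\Omega^1_Z\otimes K_Z)|_f=\OO(-2)\oplus\OO(-4)$. Hence it is zero.
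\end{proof}

We give a node the sign $+$ if it is resolved using the complex orientation, and the sign $-$ otherwise. Each resolution $M$ is oriented by the complex structure of $Y\setminus P$.

\begin{lemma}\label{top}
Every resolution $M$ is simply connected and not spin, and
$$\chi(M)\equiv-4-s\pmod{20}.$$
Changing one sign from $+$ to $-$ increases $\sigma(M)$ by $2$.
\end{lemma}

\begin{proof}
Changing a sign replaces a simply connected piece of signature $-1$ by one of signature $+1$. This leaves $\pi_1$ and $\chi$ unchanged and increases $\sigma$ by $2$. The fiber over $u_1$ contains no nodes of $Y$ and consists of two tori of self-intersection $-1$, so $M$ is not spin.

Suppose now that all signs are $+$. Every fiber has a component of multiplicity one, so $\pi_1(\Sigma)\to\pi_1(M)$ is onto. The fiber over $f_1$ is a tree of seven spheres. It has a simply connected neighborhood containing a smooth fiber, so $\pi_1(M)=1$. Finally,
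$$\chi(M)=2\chi(Z)+\mathcal B\cdot(\mathcal B+K_Z)-s=10a-4-21s,$$
and $a$ is even.
\end{proof}

Given a resolution $M$, add to the branch divisor two new fibers over nearby points of $J$. Give one sign to all six nodes on the first and one sign to all six nodes on the second, and keep the old signs. We denote the new resolution by $M^{++}$, $M^{--}$ or $M^{+-}$, according to the two signs.

\begin{lemma}\label{moves}
There are orientation preserving diffeomorphisms
\begin{align*}
M^{+-}&\cong M\#10X,\\
M^{++}\#X&\cong M\#M_{1,13}\#4X,\\
M^{--}\#X&\cong M\#M_{13,1}\#4X.
\end{align*}
\end{lemma}

\begin{proof}
We use the fact that surgery on a circle in a simply connected non-spin four-manifold produces its connected sum with $X$, for either framing \cite[Section 5.2]{GS}.

Take a small disc in $\CP^1$ containing the two new points $v_1,v_2$. Outside it, $(u-v_1)(u-v_2)$ has a square root, so the double cover is unchanged. Over it, the old fibration is smoothly trivial, together with its involution. Hence the new manifold is a fiber sum of $M$ with a resolution $V$ of
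$$(\Sigma\times\CP^1)/\ZZ_2.$$
Here $\ZZ_2$ acts by the hyperelliptic involution on $\Sigma$ and by $z\mapsto-z$ on $\CP^1$. The six nodes over $0$ have one of the given signs and the six over $\infty$ have the other.

Let $V_0$ be the part over $\{|z|\leq1\}$, resolved with sign $+$. It is the minimal resolution of $y^2=uq_0(v)$, $|u|\leq1$, where $q_0$ is a sextic with distinct roots. The resolution and the smoothing of a node are diffeomorphic. So $V_0$ is diffeomorphic to $y^2=uq_0(v)+q_1(v)$ for a small general sextic $q_1$, preserving the fibration of the boundary. This is a Lefschetz fibration with ten critical points, those of the degree six map $q_1/q_0$. Thus $V_0$ is obtained from $\Sigma\times D^2$ by attaching ten $2$-handles along circles in fibers of the boundary.

For the signs $+-$, reflection in $\{|z|=1\}$ exhibits $V$ as the double $\partial(V_0\times[0,1])$. So $V$ is obtained from $\Sigma\times S^2$ by surgery on ten circles, away from a neighborhood of some fiber. Any fiber sum of $M$ with $\Sigma\times S^2$ is $M$, because the identity component of $\operatorname{Diff}(\Sigma)$ is contractible \cite{EE}. Hence $M^{+-}$ is obtained from $M$ by surgery on ten circles, and the first formula follows from Lemma \ref{top}.

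For the signs $++$, $V$ is a complex surface fibered by rational curves over $\Sigma/\ZZ_2=\CP^1$, and $\chi(V)=16$. So $V\cong M_{1,13}$. Attach $\Sigma\times D^2\times[0,1]$ to $(M\sqcup V)\times[0,1]$ along neighborhoods of the two fibers. This gives a cobordism from $M\sqcup V$ to the fiber sum $M^{++}$. A handle decomposition of $\Sigma$ splits it into one $1$-handle, four $2$-handles and one $3$-handle. Seen from below, the level before the $3$-handle is $M\#V\#4X$. Seen from above, it is the result of surgery on one circle in $M^{++}$, which is $M^{++}\#X$. For the signs $--$ the argument is the same, with the orientation of $V$ reversed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $s\in\{1,\dots,20\}$, fix $Y$ with $b\geq b_0$. Take six resolutions of it, having $0,1,\dots,5$ negative signs. By Lemma \ref{top}, the resulting finite list realizes every pair
$$(\chi\bmod20,\ \sigma\bmod12)\qquad\text{with }\chi\equiv\sigma\pmod2.$$
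Call a manifold \emph{standard} if it is diffeomorphic to some $M_{m,n}$. By Wall's theorem \cite{W}, there is $\ell_0\geq1$ such that $M\#\ell_0X$ is standard for every $M$ on the list. By Lemma \ref{moves}, this property passes from $M$ to $M^{++}$ and to $M^{--}$, with the same $\ell_0$.

Let $\chi,\sigma$ be the invariants of the given manifold $M_{m,n}$. Choose $M$ on the list whose invariants $\chi_0,\sigma_0$ have the same residues. By Lemma \ref{moves}, the operations $++$, $--$ and $+-$ change $(\chi,\sigma)$ by $(20,-12)$, $(20,12)$ and $(20,0)$. Put
$$j=\frac{|\sigma-\sigma_0|}{12},\qquad \ell=\frac{\chi-\chi_0}{20}-j.$$
These are integers, and $\ell$ differs from $(3\chi-5|\sigma|)/60$ by a bounded amount. So $\ell\geq\ell_0$ if $C_0$ is large.

Apply $++$ or $--$ to $M$ a total of $j$ times, to reach a resolution $M'$ of signature $\sigma$. Then apply $+-$ a total of $\ell$ times. The result is diffeomorphic to $M'\#10\ell X$. It is standard and has invariants $\chi,\sigma$, so it is $M_{m,n}$. It is also a resolution of an orbifold as in Lemma \ref{KE}, and Theorem \ref{gen} applies.
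\end{proof}

\section{\bf Some generalizations}

The fibration was used mainly to recognize the smooth structure. Theorem \ref{gen} applies to other real double covers as well.

\begin{proposition}
Let $Y$ be the double cover of $\CP^2$ branched along $2d\geq8$ real lines, no three of which are concurrent. Then every resolution of $Y$, with any choice of signs at its $d(2d-1)$ nodes, carries an immortal Ricci flow with properties (1)--(3) of Theorem \ref{main}.
\end{proposition}

\begin{proof}
The bundle $K_Y$ is the pullback of $\OO(d-3)$, so it is ample. All nodes and their branches are real, which gives (H1). We check (H2) as in Lemma \ref{KE}. The residue along each line is a section of $\OO(-3)$ and vanishes. What remains is a section of $\Omega^1_{\CP^2}(-3)$, which is zero.
\end{proof}

The method has several limits. It does not reach $X$ itself or the other rational surfaces, and it leaves out the range between the slopes $\frac35$ and $\frac23$. We do not prove that a violation of the Hitchin-Thorpe inequality forces a finite time singularity. It only excludes solutions with property (2). Finally, the group $G$ is what holds each bubble in a direction in which it shrinks. We make no claim that the solutions of Theorem \ref{main} remain immortal under perturbations which break this symmetry.

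\begin{thebibliography}{CCHZ}

\bibitem[An]{An} Anderson, M. T. {\em Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. {\bf 102} (1990), 429--445

\bibitem[BKN]{BKN} Bando, S., Kasue, A. and Nakajima, H. {\em On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. {\bf 97} (1989), 313--349

\bibitem[Be]{Be} Besse, A. L. {\em Einstein manifolds}, Springer, 1987

\bibitem[Bi]{Bi} Biquard, O. {\em D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. {\bf 192} (2013), 197--252

\bibitem[BK]{BK} Brendle, S. and Kapouleas, N. {\em Gluing Eguchi-Hanson metrics and a question of Page}, arXiv:1405.0056

\bibitem[CL]{CL} Catanese, F. and LeBrun, C. {\em On the scalar curvature of Einstein manifolds}, Math. Res. Lett. {\bf 4} (1997), 843--854

\bibitem[CC]{CC} Cheeger, J. and Colding, T. H. {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. {\bf 144} (1996), 189--237

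\bibitem[CCHZ]{CCHZ} Cifarelli, C., Conlon, R., Hallgren, M. and Zhang, J. {\em Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733

\bibitem[CHM]{CHM} Conlon, R., Hallgren, M. and Ma, Z. {\em Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2502.19804

\bibitem[DO]{DO} Deruelle, A. and Ozuch, T. {\em Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075

\bibitem[EE]{EE} Earle, C. J. and Eells, J. {\em A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. {\bf 3} (1969), 19--43

\bibitem[Go]{Go} Gompf, R. E. {\em Sums of elliptic surfaces}, J. Differential Geom. {\bf 34} (1991), 93--114

\bibitem[GS]{GS} Gompf, R. E. and Stipsicz, A. I. {\em $4$-manifolds and Kirby calculus}, Grad. Stud. Math. {\bf 20}, Amer. Math. Soc., 1999

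\bibitem[H]{H} Hamilton, R. S. {\em Four-manifolds with positive curvature operator}, J. Differential Geom. {\bf 24} (1986), 153--179

\bibitem[JS]{JS} Jian, W. and Song, J. {\em Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620

\bibitem[Kob]{Kob} Kobayashi, R. {\em Einstein-K\"ahler $V$-metrics on open Satake $V$-surfaces with isolated quotient singularities}, Math. Ann. {\bf 272} (1985), 385--398

\bibitem[Ko]{Ko} Koiso, N. {\em Einstein metrics and complex structures}, Invent. Math. {\bf 73} (1983), 71--106

\bibitem[Kr]{Kr} Kronheimer, P. B. {\em A Torelli-type theorem for gravitational instantons}, J. Differential Geom. {\bf 29} (1989), 685--697

\bibitem[Lu]{Lu} Lu, P. {\em A local curvature bound in Ricci flow}, Geom. Topol. {\bf 14} (2010), 1095--1110

\bibitem[Ma]{Ma} Mandelbaum, R. {\em Irrational connected sums and the topology of algebraic surfaces}, Trans. Amer. Math. Soc. {\bf 247} (1979), 137--156

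\bibitem[P1]{P1} Perelman, G. {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159

\bibitem[P2]{P2} Perelman, G. {\em Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245

\bibitem[Se]{Se} \v Se\v sum, N. {\em Linear and dynamical stability of Ricci-flat metrics}, Duke Math. J. {\bf 133} (2006), 1--26

\bibitem[So]{So} Song, J. {\em Some type I solutions of Ricci flow with rotational symmetry}, Int. Math. Res. Not. (2015)

\bibitem[W]{W} Wall, C. T. C. {\em On simply-connected $4$-manifolds}, J. London Math. Soc. {\bf 39} (1964), 141--149

\bibitem[XZ]{XZ} Xu, T. and Zhang, Z. {\em Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834

\end{thebibliography}

\end{document}
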